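\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbf E}
\newcommand{\X}{\mathcal X}
\newcommand{\Ph}{\mathcal P}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}

\title{Lyapunov Exponents of Langevin Dynamics at Low Friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Langevin equation with friction $\gamma$ at a fixed temperature. For every non-constant smooth periodic potential, in every dimension, we prove that the top Lyapunov exponent is at least $c\gamma^{1/3}$ when $\gamma$ is small. The same bound holds for confining potentials whose Hamiltonian flow has a twisting family of KAM tori, which includes all finite $\phi^4$ lattices. No bracket condition is imposed on the linearised equation. In one degree of freedom we compute the exact asymptotics of the exponent, allowing several wells and separatrices. In particular the power $1/3$ is optimal.
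\end{abstract}

\section{Introduction}

Let $\X$ be either $\R^d$ or a flat torus $\R^d/\Gamma$, let $V$ be a smooth function on $\X$, and let $W$ be a $d$-dimensional Brownian motion. We fix an inverse temperature $\beta>0$ and consider, on the phase space $\Ph=\X\times\R^d$, the Langevin equation with friction $\gamma\in(0,1]$,
\begin{equation}\label{sde}
dq_t=p_t\,dt,\qquad dp_t=-\nabla V(q_t)\,dt-\gamma p_t\,dt+\sigma\,dW_t,\qquad \sigma^2=2\gamma/\beta .
\end{equation}
If $\X=\R^d$ we always assume that $V$ tends to $+\infty$ at infinity and that $(1+|\nabla^2V|)e^{-\beta V}$ is integrable. The solution $z_t=(q_t,p_t)$ is then global. It preserves the Gibbs probability measure $\mu\propto e^{-\beta H}dq\,dp$, where $H=\frac12|p|^2+V(q)$, and we take $z_0$ with law $\mu$. The derivative of the flow solves
\[
\dot D_t=J(q_t)D_t,\qquad D_0=\mathrm{Id},\qquad J(q)=\begin{pmatrix}0&\mathrm{Id}\\-\nabla^2V(q)&-\gamma\,\mathrm{Id}\end{pmatrix}.
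\]
This article is concerned with the sign and the size, as $\gamma\to0$, of the top Lyapunov exponent
\[
\lambda(\gamma)=\lim_{t\to\infty}\frac1t\,\E\log\|D_t\| .
\]
By ergodicity it is also the almost sure growth rate of $\|D_t\|$.

The sign of $\lambda$ determines whether infinitesimally close trajectories driven by the same noise merge or separate. For a harmonic potential $\lambda<0$ for every $\gamma$. For anharmonic potentials simulations show positive exponents at low friction, already for a particle in a double well \cite{SH}, and the synchronisation of thermostatted trajectories is of practical concern in molecular dynamics \cite{UAV}. The difficulty in proving positivity is that the equation contracts volume, while the Hamiltonian flow which it perturbs may have no positive exponent at all. When $d\ge2$, moreover, this flow is not understood on much of the phase space.

\subsection{Outline of the Paper}

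Our averaging step resembles a device from X.-M. Li's work on random differential equations \cite{Li}. There a Poisson equation for the fast motion converts an oscillating term into a small remainder and exposes an effective operator in H\"ormander form. The fast motion need not have a unique invariant measure, the average being a projection onto the kernel of its generator. We average the linearisation of (\ref{sde}) in a similar way. The fast motion is the rotation on invariant tori of the Hamiltonian flow. The slow variable is the direction of a suitably rescaled tangent vector, which moves on the time scale $\gamma^{-1/3}$.

Section \ref{s-ex} defines the families of tori that we use and gives examples. In Section \ref{s-pre} we bound a Fisher information of the direction process by $\lambda+\gamma/2$. The bound can be tested with functions supported near the tori, so that nothing has to be known about the dynamics elsewhere. In Section \ref{s-red} we solve the Poisson equation and identify the effective operator. Section \ref{s-low} shows that if $\lambda$ were $o(\gamma^{1/3})$, the vector fields of this operator would have a common invariant measure, and that they have none. Sections \ref{s-unif} and \ref{s-conv} treat $d=1$, where the main task is to estimate the contribution of the critical energy levels.

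\subsection{Main Theorems}

{\bf Theorem \ref{thm-low} and Corollary \ref{cor}.} {\it Suppose that one of the following holds:
\begin{itemize}
\item[(a)] $\X$ is a torus, of any dimension, and $V$ is not constant;
\item[(b)] $\X=\R^d$ and the Hamiltonian flow has a twisting family of tori (Definition \ref{def}).
\end{itemize}
Then there are $c,\gamma_0>0$ such that $\lambda(\gamma)\ge c\,\gamma^{1/3}$ for all $\gamma\le\gamma_0$.}
\medskip

Case (b) contains every potential $\sum_i a_iq_i^{2n}+P(q)$ with $a_i>0$, $n\ge2$ and $P$ a polynomial of degree less than $2n$. In neither case do we assume that the Hamiltonian is close to an integrable one at typical energies, or that the temperature is high or low.

Now let $d=1$. For a point $z$ on a periodic orbit of the Hamiltonian flow, let $T$ be the period, $T'$ its derivative with respect to the energy, and $\langle\cdot\rangle$ the time average over the orbit.
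\medskip

{\bf Theorem \ref{thm-1d}.} {\it Let $V$ be a smooth function on a circle, or a polynomial on $\R$ of even degree at least $4$ with positive leading coefficient. Suppose that its critical points are non-degenerate. Then
\begin{equation}\label{Lambda}
\lim_{\gamma\to0}\frac{\lambda(\gamma)}{\gamma^{1/3}}=\Lambda:=\lambda_0\Big(\frac2\beta\Big)^{1/3}\int_\Ph\Big|\frac{T'}{T}\Big|^{2/3}\big\langle V'^2\big\rangle^{1/3}d\mu\in(0,\infty),
\end{equation}
where $\lambda_0=6^{1/3}\sqrt\pi/(2\Gamma(\frac16))\approx0.2893$.}
\medskip

This covers the pendulum and the double well. For a sum $V_1(q_1)+\dots+V_d(q_d)$ of such potentials, $\lambda$ is the largest of the $d$ one-dimensional exponents. So the power $1/3$ in the first theorem cannot be improved in any dimension.

\subsection{Classical Theorems}

M. Pinsky and V. Wihstutz \cite{PW} studied nilpotent linear systems perturbed by noise of amplitude $\sigma$, and found exponents of order $\sigma^{2/3}$ by an anisotropic change of scale. We use the same scaling. P. Baxendale and L. Goukasian \cite{BG} transferred it to planar Hamiltonian systems by means of a moving frame. For the single-well Duffing oscillator, $V=aq^2/2+bq^4/4$ with $a,b>0$, the law $\lambda\sim\Lambda\gamma^{1/3}$ was put forward by L. Arnold, P. Imkeller and N. Sri Namachchivaya \cite{AIS} and proved recently by Baxendale \cite{Bax26}. This is the result closest to ours. For the related problem of shear-induced chaos in the Hopf normal form see D. Chemnitz and M. Engel \cite{CE}. These works on nonlinear equations are planar, and they rely on a description of the unperturbed flow on the whole phase space.

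A second line of work bounds exponents from below by an entropy. It goes back to H. Furstenberg \cite{Fur}, F. Ledrappier \cite{Led} and Baxendale \cite{Bax89}. J. Bedrossian, A. Blumenthal and S. Punshon-Smith \cite{BBPS} expressed this entropy as a Fisher information. Combining their identity with hypoelliptic regularity, they proved $\lambda/\gamma\to\infty$ for weakly damped equations with an Euler-like nonlinearity, provided that the direction process satisfies H\"ormander's condition. Our Proposition \ref{info} is a one-sided, dual form of their identity. We prove it by time reversal, in the manner of H. F\"ollmer \cite{Fol}, so that no density is needed. This matters here, because H\"ormander's condition for the direction process fails for some of our potentials, separable ones for instance.

To our knowledge, neither positivity for a general class of potentials with $d\ge2$, nor the formula (\ref{Lambda}) in the presence of separatrices, has been proved before.

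\subsection{Further Questions}

(1) On $\R^d$ our proof needs invariant tori. Is $\lambda(\gamma)>0$ at low friction for every potential of superquadratic growth?

(2) In the setting of Theorem \ref{thm-low}, are all of the $d$ largest exponents positive?

(3) We obtain only a lower bound when $d\ge2$. If the Hamiltonian flow has positive entropy with respect to $\mu$, does $\lambda(\gamma)$ stay bounded away from zero?
\medskip

{\it Notation.} We write $\T^d=\R^d/2\pi\mathbb Z^d$, with normalised Haar measure $d\theta$, and $\Sp$ for the unit sphere of $\R^{2d}$. Throughout,
\[
\eps=\gamma^{1/3},\qquad X_0=p\cdot\pa_q-\nabla V\cdot\pa_p,\qquad X_k=\pa_{p_k}\ \ (1\le k\le d),\qquad Z=-p\cdot\pa_p .
\]
Constants $C$ may change from line to line and do not depend on $\gamma$.

\section{Examples}\label{s-ex}

\begin{definition}\label{def}
Let $U\subset\R^d$ be open and let $K\subset U$ be a compact set of positive Lebesgue measure. A {\it family of tori} over $K$ consists of a smooth map $\omega:U\to\R^d$ and a smooth diffeomorphism $\Psi$ of $\T^d\times U$ onto an open subset of $\Ph$, such that
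\[
t\mapsto\Psi(\theta+t\omega(I),I)
\]
is an orbit of $X_0$ for all $(\theta,I)\in\T^d\times K$. The family is {\it twisting} if $\pa_I\omega$ is invertible on $K$.
\end{definition}

We use $(\theta,I)$ as coordinates; they need not be symplectic. In them
\[
X_0=\omega(I)\cdot\pa_\theta+R,
\]
where $R$ is a smooth vector field that vanishes on $\T^d\times K$. We call the family {\it reduced} if all derivatives of $R$ also vanish on $\T^d\times K$, and $k\cdot\omega(I)\neq0$ for all $I\in K$ and $k\in\mathbb Z^d\setminus\{0\}$.

\begin{lemma}\label{reduced}
A twisting family becomes reduced when $K$ is replaced by a suitable compact subset of positive measure.
\end{lemma}

\begin{proof}
Since $\omega$ is a local diffeomorphism near $K$, the resonant points of $K$ form a null set. Let $f$ be a smooth function that vanishes on $K$, and let $I\in K$ be a density point. All derivatives of $f$ vanish at $I$: otherwise the first non-zero term of the Taylor series would make $f$ non-zero on a truncated open cone with vertex $I$. Apply this to the components of $\pa_\theta^\alpha R(\theta,\cdot)$. Any compact set of positive measure consisting of non-resonant density points will now do.
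\end{proof}

Examples come from the KAM theorem with smooth dependence on the frequency, which we use in the following form.

\begin{theorem}[J. P\"oschel \cite{Pos}]\label{kam}
Let $H_0(I)$ be real analytic near a point of $\R^d$ at which its Hessian is invertible, and let $B$ be a small ball around this point. There is a finite $r$ with the following property. If $f\in C^\infty(\T^d\times\bar B)$ is small enough in $C^r$, then the flow of $H_0+f$ has a family of tori with $\omega=\nabla H_0$. The map $\Psi$ is $C^\infty$, and it is as close to the identity as we wish if $f$ is small enough.
\end{theorem}

{\bf Periodic potentials.} Let $\X=\R^d/\Gamma$. If $(q(t),p(t))$ is an orbit for the potential $s^{-2}V$, then $(q(st),sp(st))$ is an orbit for $V$. After a linear symplectic change of variables taking $\X$ to $\T^d$, the kinetic energy is a positive definite quadratic form in the actions. Theorem \ref{kam} therefore applies to $\frac12|p|^2+s^{-2}V$ for large $s$. Thus {\it every} smooth periodic potential has a twisting family, located at high energy. Each of its tori projects onto $\X$, because the projection is close to a diffeomorphism and so has non-zero degree.
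\medskip

{\bf Anharmonic lattices.} Let $V=\sum_ia_iq_i^{2n}+P(q)$ on $\R^d$, with $a_i>0$, $n\ge2$ and $\deg P<2n$. Substitute $(sq,s^np)$ for $(q,p)$ and rescale time. The Hamiltonian becomes
\[
\sum_i\big(\tfrac12p_i^2+a_iq_i^{2n}\big)+s^{-2n}P(sq).
\]
In action-angle variables the first term is $\sum_ic_iI_i^{2n/(n+1)}$ with $c_i>0$, and its Hessian is invertible where all $I_i>0$. The second term tends to zero in $C^r$ on compact sets as $s\to\infty$. Hence there is a twisting family. This includes single or double quartic wells placed on the vertices of a finite graph and coupled by springs of any strength.
\medskip

{\bf One degree of freedom.} A band of periodic orbits is a family of tori with $R=0$. It has a twisting subfamily unless the period is constant.

\section{Preliminary Estimates}\label{s-pre}

For a vector field $X$ on $\Ph$, let $\hat X$ be the vector field on $T\Ph$ that generates the derivative of the flow of $X$. This construction does not depend on coordinates. The process $(z_t,D_tv)$ has generator
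\begin{equation}\label{gen}
\LL=\hat X_0+\gamma\hat Z+\frac\gamma\beta\sum_{k=1}^d\hat X_k^2 .
\end{equation}
In the Cartesian coordinates $(q,p,v)$ we have $\hat X_k=\pa_{p_k}$ and $\LL\log|v|=\langle v,Jv\rangle/|v|^2$. We identify functions on $\Ph\times\Sp$ with functions of $(z,v)$, $v\neq0$, that are homogeneous of degree zero in $v$. The matrix $M_t=e^{\gamma t/2}D_t$ has determinant one, so its exponent satisfies
\[
\kappa:=\lambda+\gamma/2\ge0 .
\]

\begin{proposition}\label{info}
For each $\gamma$ there is a probability measure $\nu=\nu_\gamma$ on $\Ph\times\Sp$, with first marginal $\mu$, such that
\begin{equation}\label{stat}
\int\LL\log|v|\,d\nu=\lambda,\qquad\int\LL F\,d\nu=0\quad\text{for all }F\in C_c^\infty(\Ph\times\Sp),
\end{equation}
and, for all $G\in C_c^\infty(\Ph\times\Sp;\R^d)$,
\begin{equation}\label{fisher}
\Big|\int\sum_k\big(\hat X_kG_k-\beta p_kG_k\big)\,d\nu\Big|^2\le\frac{2d\beta\kappa}{\gamma}\int|G|^2\,d\nu .
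\end{equation}
\end{proposition}

\begin{proof}
{\it Step 1.} Let $v_0$ be uniform on $\Sp$ and independent of $(z_0,W)$, and put $v_t=D_tv_0/|D_tv_0|$. The measures $\frac1\tau\int_0^\tau\mathrm{Law}(z_t,v_t)\,dt$ have first marginal $\mu$, so they are tight. Let $\nu$ be a weak limit along a sequence $\tau\to\infty$. The second identity in (\ref{stat}) follows from Dynkin's formula.

If $e$ is a unit vector of maximal expansion for a matrix $D$, then $\|D\|\,|\langle e,v_0\rangle|\le|Dv_0|\le\|D\|$. Since $\log|\langle e,v_0\rangle|$ is integrable, with a law independent of $e$,
\begin{equation}\label{growth}
\E\int_0^\tau\langle v_t,J(q_t)v_t\rangle\,dt=\E\log|D_\tau v_0|=\lambda\tau+o(\tau).
\end{equation}
The integrand is bounded by $2+|\nabla^2V(q_t)|$, and this function is $\mu$-integrable. We may therefore pass to the limit, which gives the first identity in (\ref{stat}).

{\it Step 2.} Fix $\tau$. Let $\mathbb P$ be the joint law of the path $(z_t)_{t\le\tau}$ and the {\it final} direction $v_\tau$. Let $\mathbb Q$ be the product of the law of the path and the uniform measure on $\Sp$. As $\det M_\tau=1$, the conditional law of $v_\tau$ given the path has density $u\mapsto|M_\tau^{-1}u|^{-2d}$. At $u=v_\tau$ this density equals $|M_\tau v_0|^{2d}$. By (\ref{growth}), the relative entropy is
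\begin{equation}\label{ent}
\mathrm{Ent}(\mathbb P|\mathbb Q)=2d\,\E\log|M_\tau v_0|=2d\kappa\tau+o(\tau).
\end{equation}
Under either measure we define $v_t$ as the direction of $D_tD_\tau^{-1}v_\tau$. It is a function of $v_\tau$ and of the path on $[t,\tau]$.

{\it Step 3.} The stationary solution of (\ref{sde}) has the same law as its reversal $(q_{\tau-s},-p_{\tau-s})_{s\le\tau}$. Put
\[
B_t=W_t-\sigma\beta\int_0^tp_s\,ds,\qquad\text{so that}\qquad\sigma B_t=p_t-p_0+\int_0^t\big(\nabla V(q_s)-\gamma p_s\big)\,ds .
\]
The second formula shows that the Brownian motion driving the reversed process is $\tilde W_s=B_\tau-B_{\tau-s}$. Under $\mathbb Q$ it is still a Brownian motion when the reversed filtration is enlarged by $v_\tau$.

Let $g_t=G(z_t,v_t)$. The process $g_{\tau-s}$ is bounded, continuous and adapted to this enlarged filtration. Its It\^o integral against $\tilde W$ is
\[
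\mathcal I=\lim\sum_ig_{t_{i+1}}\cdot(B_{t_{i+1}}-B_{t_i}),
\]
a limit in $\mathbb Q$-probability along partitions of $[0,\tau]$, and $\E_{\mathbb Q}\exp\big(\mathcal I-\frac12\int_0^\tau|g_t|^2dt\big)=1$. By the variational inequality for relative entropy,
\begin{equation}\label{dv}
\E_{\mathbb P}\Big(\mathcal I-\frac12\int_0^\tau|g_t|^2dt\Big)\le\mathrm{Ent}(\mathbb P|\mathbb Q).
\end{equation}

The sums converge also in $\mathbb P$-probability, since $\mathbb P\ll\mathbb Q$. Under $\mathbb P$, $g$ is a semimartingale in the forward filtration generated by $z_0,v_0$ and $W$, and its $k$-th component has bracket $\sigma\int\hat X_kG_k\,dt$ with $W^k$. Hence
\[
\mathcal I=\int_0^\tau g_t\cdot dW_t+\sigma\int_0^\tau\sum_k\big(\hat X_kG_k-\beta p_kG_k\big)(z_t,v_t)\,dt .
\]
Insert this in (\ref{dv}), divide by $\tau$, and let $\tau\to\infty$ along the sequence of Step 1. By (\ref{ent}),
\[
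\sigma\int\sum_k\big(\hat X_kG_k-\beta p_kG_k\big)\,d\nu-\frac12\int|G|^2d\nu\le2d\kappa .
\]
Replacing $G$ by $aG$ and optimising over $a\in\R$ gives (\ref{fisher}).
\end{proof}

\section{A Reduction}\label{s-red}

Fix a reduced family of tori. If a tangent vector has components $(\delta\theta,\delta I)$, we give it the coordinates
\[
x=\delta\theta,\qquad y=\delta I/\eps,\qquad w=(x,y)/|(x,y)|\in\Sp .
\]
In these coordinates the lift of $X=a\cdot\pa_\theta+b\cdot\pa_I$ is
\begin{equation}\label{lift}
\hat X=a\cdot\pa_\theta+b\cdot\pa_I+\big(\pa_\theta a\,x+\eps\,\pa_Ia\,y\big)\cdot\pa_x+\big(\eps^{-1}\pa_\theta b\,x+\pa_Ib\,y\big)\cdot\pa_y .
\end{equation}
Write $X_k=a_k\cdot\pa_\theta+b_k\cdot\pa_I$ for $1\le k\le d$. We define the linear vector fields
\[
Y_0=(\pa_I\omega\,y)\cdot\pa_x,\qquad Y_k=(\pa_\theta b_k\,x)\cdot\pa_y ,
\]
and the effective operator
\begin{equation}\label{eff}
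\bar\LL=Y_0+\frac1\beta\sum_{k=1}^d\int_{\T^d}Y_k^2\,d\theta .
\end{equation}
None of these differentiates in $\theta$ or $I$, and none depends on $\eps$.

The set $K$ may have empty interior, so we localise with a shrinking cut-off. Let $\chi_\eps:U\to[0,1]$ be smooth, equal to $1$ on $K$, and zero at distance more than $\eps^{1/2}$ from $K$, with $|\pa^j\chi_\eps|\le C\eps^{-j/2}$ for $j=1,2$.

\begin{lemma}\label{expand}
For every smooth function $F(\theta,I,w)$ and $1\le k\le d$ we have, uniformly as $\eps\to0$,
\begin{align}
\eps\hat X_k(\chi_\eps F)&=\chi_\eps Y_kF+O(\eps^{1/2}),\label{e1}\\
\LL(\chi_\eps F)&=\chi_\eps\,\omega\cdot\pa_\theta F+\eps\chi_\eps\Big(Y_0F+\frac1\beta\sum_kY_k^2F\Big)+O(\eps^{3/2}).\label{e2}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{lift}), $\hat X_k=\eps^{-1}Y_k+Y_k'$, where the coefficients of $Y_k'$ and their derivatives are bounded near $\T^d\times K\times\Sp$, uniformly in $\eps$. Each application of $Y'_k$ to $\chi_\eps$ costs at most a factor $C\eps^{-1/2}$, while $Y_k\chi_\eps=0$. This gives (\ref{e1}), and also
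\[
\gamma\hat X_k^2(\chi_\eps F)=\eps\chi_\eps Y_k^2F+O(\eps^{3/2}),\qquad\gamma\hat Z(\chi_\eps F)=O(\eps^2).
\]
Next, $\hat X_0=\omega\cdot\pa_\theta+\eps Y_0+\hat R$. The family is reduced, so by Taylor's formula $R$ and its first derivatives are $O(\eps^3)$ on the support of $\chi_\eps$. Thus $\hat R(\chi_\eps F)=O(\eps^2)$. Adding the terms of (\ref{gen}) gives (\ref{e2}).
\end{proof}

Let $m_\eps$ be the measure $\chi_\eps\nu_\gamma$, written in the coordinates $(\theta,I,w)$. For small $\eps$ these measures live on a fixed compact set. Their $(\theta,I)$-marginals are $\chi_\eps\mu$, and these converge in total variation to the restriction of $\mu$ to $\T^d\times K$. So every weak limit point $m$ of $m_\eps$, as $\eps\to0$, has this restriction as its marginal. In particular $m$ is not zero.

\begin{lemma}\label{average}
Every such limit point has the form $m=d\theta\otimes\bar m(dI,dw)$, and
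\begin{equation}\label{limstat}
\int\bar\LL F\,d\bar m=0\qquad\text{for all smooth }F(I,w).
\end{equation}
\end{lemma}

\begin{proof}
Let $k\in\mathbb Z^d\setminus\{0\}$ and let $F(I,w)$ be smooth. Since $K$ is compact, $k\cdot\omega$ does not vanish on a neighbourhood of $K$. There the Poisson equation for the fast motion,
\[
\omega\cdot\pa_\theta\psi=e^{ik\cdot\theta}F,
\]
has the smooth solution $\psi=e^{ik\cdot\theta}F/(ik\cdot\omega)$. By (\ref{stat}), $\LL(\chi_\eps\psi)$ has integral zero, so (\ref{e2}) gives $\int e^{ik\cdot\theta}F\,dm_\eps=O(\eps)$. Thus all non-zero Fourier coefficients of $m$ in $\theta$ vanish, which is the product structure.

Now apply (\ref{stat}) and (\ref{e2}) to $F$ itself, for which $\pa_\theta F=0$. Dividing by $\eps$ and passing to the limit, we get
\begin{equation}\label{limstat2}
\int\Big(Y_0F+\frac1\beta\sum_kY_k^2F\Big)\,dm=0 .
\end{equation}
In view of the product structure this is (\ref{limstat}).
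\end{proof}

\section{The Lower Bound}\label{s-low}

We first examine the directions that are annihilated by all of $Y_1,\dots,Y_d$. For $x\in\R^d$ write $\pa_x^\theta=x\cdot\pa_\theta$.

\begin{lemma}\label{geom}
Consider a reduced twisting family, a point $I\in K$ and a vector $x\ne0$. Suppose that $\pa^\theta_xb_k(\theta,I)=0$ for all $\theta$ and all $k$. Then, on the torus $\Psi(\T^d,I)$, the vector $\pa_x^\theta q$ is a constant $c\neq0$, and $\nabla^2V(q)\,c=0$.
\end{lemma}

\begin{proof}
Let $\varpi=\sum_kdp_k\wedge dq_k$, and on the torus put
\[
A_{ij}=\varpi(\pa_{I_i},\pa_{\theta_j}),\qquad N_{ij}=\varpi(\pa_{\theta_i},\pa_{\theta_j}).
\]
Since $R$ and its derivative vanish there, the linearised Hamiltonian flow fixes $\pa_{\theta_j}$ and sends $\pa_{I_i}$ to $\pa_{I_i}+t\sum_l\pa_{I_i}\omega_l\,\pa_{\theta_l}$. It preserves $\varpi$. Hence $N(\theta)=N(\theta+t\omega)$ and
\[
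A(\theta)=A(\theta+t\omega)+t\,(\pa_I\omega)^{\!\top}N(\theta).
\]
As $A$ is bounded and $\pa_I\omega$ is invertible, $N=0$. Then $A$ is constant, because the orbits are dense in the torus. It follows that
\begin{equation}\label{qb}
\pa_{\theta_j}q_k=\varpi(X_k,\pa_{\theta_j})=\sum_ib_k^i\,A_{ij}.
\end{equation}
By hypothesis $\pa_x^\theta$ annihilates the right hand side. So $\pa_x^\theta q$ is a constant vector $c$.

On the torus the equations of motion read $p=\omega\cdot\pa_\theta q$ and $\omega\cdot\pa_\theta p=-\nabla V(q)$. Applying $\pa_x^\theta$ gives $\pa_x^\theta p=0$ and then $\nabla^2V(q)c=0$. Finally $c\neq0$, since $\pa_x^\theta(q,p)=(c,0)$ and $\Psi$ is an immersion.
\end{proof}

\begin{theorem}\label{thm-low}
Suppose that the Hamiltonian flow has a twisting family of tori. If $\X$ is a torus, suppose also that each torus of the family projects onto $\X$, and that there is no $c\ne0$ with $c\cdot\nabla V\equiv0$. Then
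\[
\liminf_{\gamma\to0}\gamma^{-1/3}\lambda(\gamma)>0 .
\]
\end{theorem}

\begin{proof}
By Lemma \ref{reduced} we may assume that the family is reduced. Suppose that the conclusion fails. Since $\kappa\ge0$ and $\kappa-\lambda=\eps^3/2$, there is a sequence $\gamma\to0$ along which $\kappa/\eps\to0$. We may assume that $m_\eps\to m$ along it.

{\it Step 1.} Let $F(\theta,I,w)$ be smooth and let $1\le k\le d$. Apply (\ref{fisher}) to the vector $G$ whose $k$-th component is $\chi_\eps F$ and whose other components are zero. Multiplying by $\eps$ and using (\ref{e1}), we obtain
\[
\Big|\int Y_kF\,dm_\eps\Big|\le C\eps\Big(\frac\kappa\gamma\Big)^{1/2}+C\eps^{1/2}=C\Big(\frac\kappa\eps\Big)^{1/2}+C\eps^{1/2}\longrightarrow0 .
\]
So $\int Y_kF\,dm=0$ for all smooth $F$, and $m$ is invariant under the flow of each $Y_k$. In particular the second order terms in (\ref{limstat2}) vanish. What remains of (\ref{limstat2}) says that $\bar m$ is invariant under the flow of $Y_0$.

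{\it Step 2.} The flow of $Y_0$ sends the direction of $(x,y)$ to that of $(x+t\,\pa_I\omega\,y,\,y)$. Since $\pa_I\omega$ is invertible, the $y$-component of the normalised vector tends to zero as $t\to\infty$. By invariance and dominated convergence, $\int|y|\,d\bar m=0$. Thus $|x|=1$ almost everywhere.

The flow of $Y_k$ sends the direction of $(x,y)$ to that of $(x,\,y+t\,\pa_x^\theta b_k)$. It preserves the set $\{\pa_x^\theta b_k\ne0\}$, and on this set the $x$-component of the normalised vector tends to zero. The same argument shows that the set has $m$-measure zero.

Now $m=d\theta\otimes\bar m$ with $\bar m\ne0$. So there are $I\in K$ and a unit vector $x$ such that $\pa_x^\theta b_k(\theta,I)=0$ for every $k$ and almost every $\theta$. By continuity this holds for every $\theta$.

{\it Step 3.} Let $c\neq0$ be given by Lemma \ref{geom}. If $\X=\R^d$, then $q$ is a periodic function of $\theta$, so $c=\int\pa_x^\theta q\,d\theta=0$. If $\X$ is a torus, then $\nabla^2V\,c=0$ on all of $\X$. So $c\cdot\nabla V$ is constant, and it vanishes because its mean is zero. In both cases we have a contradiction.
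\end{proof}

\begin{corollary}\label{cor}
If $\X=\R^d/\Gamma$ and $V$ is not constant, then $\liminf_{\gamma\to0}\gamma^{-1/3}\lambda(\gamma)>0$.
\end{corollary}

\begin{proof}
Let $L\ne\{0\}$ be the linear span of the frequencies that occur in the Fourier series of $V$, and let $\pi$ be the orthogonal projection onto $L$. Since $L$ is spanned by vectors of the dual lattice, $\pi(\Gamma)$ is a lattice in $L$. We have $V=\tilde V\circ\pi$, where $\tilde V$ is a smooth function on $L/\pi(\Gamma)$ that is not constant along any direction of $L$.

The process $(\pi q_t,\pi p_t)$ is the stationary Langevin process for $\tilde V$, and its derivative flow is the restriction of $D_t$ to $L\times L$. Its exponent is therefore at most $\lambda(\gamma)$. By the first example of Section \ref{s-ex}, Theorem \ref{thm-low} applies to $\tilde V$.
\end{proof}

\begin{remark}
The heat bath need not act on all particles. Take a chain with potential $\sum_{i}u(q_i)+\frac12\sum_{i<d}(q_{i+1}-q_i)^2$, where $u$ is a quartic polynomial with positive leading coefficient. Keep the friction and the noise only in the equation for $p_1$. Sections \ref{s-pre} and \ref{s-red} remain valid with all sums restricted to $k=1$, with $Z=-p_1\pa_{p_1}$, $M_t=e^{\gamma t/2d}D_t$ and $\kappa=\lambda+\gamma/2d$. Step 2 above and (\ref{qb}) then show that $\pa_x^\theta q_1$ is constant, hence zero. Applying $\pa_x^\theta$ to the equation of motion of $q_i$, for $i=1,2,\dots$ in turn, gives $\pa_x^\theta q_{i+1}=0$. Thus $\pa_x^\theta\Psi=0$, which is impossible. So $\lambda\ge c\gamma^{1/3}$ at low friction also for a chain of any length that is thermostatted at one end.
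\end{remark}

\section{Uniform Estimates}\label{s-unif}

From now on $d=1$, and we make the following assumption.

\begin{assumption}\label{ass}
$V$ is a smooth function on a circle, or a polynomial on $\R$ of even degree at least $4$ with positive leading coefficient. Its critical points are non-degenerate.
\end{assumption}

Let $\mathcal C$ be the finite set of critical values of $V$. The set $\{H\notin\mathcal C\}$ has full measure and is a finite union of cylinders foliated by periodic orbits. On each cylinder we take as coordinates the energy $E$ and an angle $\theta\in\T$ with $X_0=\omega(E)\pa_\theta$, where $\omega=2\pi/T$. Subscripts $\theta,E,I$ will denote partial derivatives. Differentiating $E=\frac12p^2+V(q)$ in $E$ gives $q_\theta p_E-q_Ep_\theta=1/\omega$. Therefore
\begin{equation}\label{aa}
\mu\propto e^{-\beta E}\omega^{-1}d\theta\,dE,\qquad X_1=-\omega q_E\,\pa_\theta+p\,\pa_E .
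\end{equation}

Fix a smooth function $h:\R\setminus\mathcal C\to(0,1]$ that equals $\mathrm{dist}(E,\mathcal C)$ near $\mathcal C$ and equals $1$ outside a bounded set. Put $\ell=2+|\log h|+|E|$. We say that a function $f$ belongs to $S^r$ if, for all $i,j\ge0$, there is $C$ with
\[
|(h\pa_E)^i\pa_\theta^jf|\le Ch^{-r}\ell^{C}.
\]
The next lemma is proved in the Appendix.

\begin{lemma}\label{symbols}
The origin of $\theta$ can be chosen so that $p,\ q_\theta,\ \omega,\ \omega^{-1}\in S^0$ and $q_E\in S^1$.
\end{lemma}

We replace $E$ by a coordinate $I$ with $dI=h^{-1/3}dE$. Then $\pa_I=h^{1/3}\pa_E$ maps $S^r$ to $S^{r+2/3}$, and by (\ref{aa}),
\begin{equation}\label{orders}
X_1=a\,\pa_\theta+b\,\pa_I,\qquad a\in S^1,\qquad b=h^{-1/3}p\in S^{1/3},\qquad\omega_I\in S^{2/3}.
\end{equation}
The purpose of this choice is to give $\omega_I$ and $b_\theta^2$ the same, integrable, order. With $x,y,Y_0,Y_1$ as in Section \ref{s-red}, define
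\[
\N=\tfrac12\log(x^2+y^2),\qquad Q=Y_0\N+\beta^{-1}Y_1^2\N .
\]
The function $Q$ of $(\theta,I,w)$ does not depend on $\eps$. By (\ref{orders}), (\ref{aa}) and Lemma \ref{symbols},
\begin{equation}\label{dom}
|Q|\le Ch^{-2/3}\ell^C,\qquad\int h^{-2/3}\ell^{C}\,d\mu<\infty\quad\text{for every }C .
\end{equation}

\begin{proposition}\label{unif}
As $\gamma\to0$, $\ \lambda(\gamma)/\eps=\int Q\,d\nu_\gamma+o(1)$.
\end{proposition}

\begin{proof}
Let $\delta=\eps^{6/5}$ and $E_\gamma=|\log\gamma|^2$. Choose a smooth function $\chi(E)$ with values in $[0,1]$ and with $|\chi'|\le C\delta^{-1}$, $|\chi''|\le C\delta^{-2}$, such that
\[
\chi=0\ \text{ if }h\le\delta\text{ or }E\ge E_\gamma+1,\qquad\chi=1\ \text{ if }h\ge2\delta\text{ and }E\le E_\gamma .
\]
On the support of $\chi$ we have $\ell\le C|\log\gamma|^2$ and $\eps h^{-2/3}\le\eps^{1/5}$. Put $\Delta=\N-\log|v|$. Then $\chi\Delta\in C_c^\infty(\Ph\times\Sp)$. We add $\int\LL(\chi\Delta)\,d\nu=0$ to the first identity in (\ref{stat}), and use $\hat X_1\log|v|=0$, to get
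\begin{equation}\label{split}
\lambda=\int\chi\,\LL\N\,d\nu+\int\Big((1-\chi)\LL\log|v|+\Delta\,\LL\chi+\frac{2\gamma}\beta\,(X_1\chi)\,\hat X_1\N\Big)\,d\nu .
\end{equation}

{\it Step 1: the first integral.} By (\ref{lift}), $\hat X_1=\eps^{-1}Y_1+Y'$, where
\[
Y_1=b_\theta\,x\pa_y,\qquad Y'=a\,\pa_\theta+h^{-1}p\,(h\pa_E)+a_\theta\,x\pa_x+\eps a_I\,y\pa_x+b_I\,y\pa_y .
\]
Here $b_\theta\in S^{1/3}$ and $a_I\in S^{5/3}$, and the other coefficients of $Y'$ lie in $S^1$. On the support of $\chi$ we have $\eps h^{-5/3}\le h^{-1}$. So all coefficients of $Y'$ obey the bounds of $S^1$ there, uniformly in $\eps$. The field $Z=-pX_1$ has components in the same classes as $X_1$, so $\hat Z$ has the same structure.

Linear vector fields in $(x,y)$ map $\N$ to smooth homogeneous functions of degree zero. Hence, on the support of $\chi$,
\begin{gather*}
|\hat X_1\N|+|\hat Z\N|\le C\eps^{-1}h^{-1/3}\ell^C,\\
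|\hat X_1^2\N-\eps^{-2}Y_1^2\N|\le C(\eps^{-1}h^{-4/3}+h^{-2})\ell^C\le C\eps^{-1}h^{-4/3}\ell^C .
\end{gather*}
Also $\hat X_0\N=\eps Y_0\N$. Since $\gamma=\eps^3$, we conclude that
\[
|\LL\N-\eps Q|\le C\eps^2h^{-4/3}\ell^C\le C\eps^{6/5}h^{-2/3}\ell^C .
\]
The first marginal of $\nu$ is $\mu$, and $\chi\to1$ almost everywhere for $\mu$. By (\ref{dom}), the first integral in (\ref{split}) is $\eps\int Q\,d\nu+o(\eps)$.

{\it Step 2: the second integral.} Its integrand vanishes outside $\mathcal B=\{h\le2\delta\}\cup\{E\ge E_\gamma\}$. The linear map $(x,y)\mapsto v$ has entries bounded by $Ch^{-1}\ell^C$, and its determinant is $\eps h^{1/3}/\omega$. On the support of $\chi$, this map and its inverse are thus bounded by a power of $1/\eps$, and $|\Delta|\le C|\log\gamma|$. It follows that
\begin{align*}
|\Delta\,\LL\chi|&\le C\gamma\delta^{-2}|\log\gamma|^C=C\eps^{3/5}|\log\gamma|^C,\\
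\gamma|X_1\chi|\,|\hat X_1\N|&\le C\eps^2\delta^{-4/3}|\log\gamma|^C=C\eps^{2/5}|\log\gamma|^C .
\end{align*}
Finally $|\LL\log|v||\le2+|V''|$. The second integral is therefore at most
\[
C\int_{\mathcal B}(1+|V''|)\,d\mu\le C\delta|\log\delta|^C+Ce^{-\beta E_\gamma/2}=o(\eps).\qedhere
\]
\end{proof}

\section{Convergence in One Degree of Freedom}\label{s-conv}

We use a classical fact about the linear equation $dx=y\,dt$, $dy=x\,dB$, where $B$ is a real Brownian motion. Its projection to the space of lines has a unique stationary law, and the corresponding growth rate is $\lambda_0=6^{1/3}\sqrt\pi/(2\Gamma(\frac16))$; see \cite{PW,AX,DG}. By scaling, the equation
\begin{equation}\label{lin}
dx=\alpha y\,dt,\qquad dy=\varsigma x\,dB
\end{equation}
has growth rate $\lambda_0|\alpha\varsigma|^{2/3}$ whenever the initial direction has a stationary law. This is true also if $\alpha\varsigma=0$, since the solution matrix and its inverse then grow at most polynomially.

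\begin{theorem}\label{thm-1d}
Under Assumption \ref{ass}, $\gamma^{-1/3}\lambda(\gamma)$ converges as $\gamma\to0$ to the number $\Lambda$ in (\ref{Lambda}), and $0<\Lambda<\infty$.
\end{theorem}

\begin{proof}
By Proposition \ref{unif} it suffices to find the limit of $\int Q\,d\nu_\gamma$. By (\ref{dom}), the part of this integral that lies outside a large compact subset of the cylinders is small, uniformly in $\gamma$. So we may consider one cylinder and restrict $I$ to a compact interval $K$.

This is a reduced family of tori, with $R=0$. Let $m=d\theta\otimes\bar m$ be a limit point as in Lemma \ref{average}. Along the corresponding sequence,
\[
\int_{\{I\in K\}}Q\,d\nu_\gamma=\int Q\,dm_\eps+o(1)\longrightarrow\int\bar\LL\N\,d\bar m .
\]
For fixed $I$, the operator $\bar\LL$ in (\ref{eff}) is the generator of (\ref{lin}) with
\[
\alpha=\omega_I,\qquad\varsigma^2=\frac2\beta\langle b_\theta^2\rangle .
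\]
Disintegrate $\bar m$ with respect to $I$, whose law is that induced by $\mu$, and call the conditional laws $\bar m_I$. Apply (\ref{limstat}) to products of a function of $I$ and a function of $w$. This shows that, for almost every $I$, $\bar m_I$ is stationary for the direction process of (\ref{lin}). By It\^o's formula $\int\bar\LL\N\,d\bar m_I$ is the corresponding growth rate, so it equals $\lambda_0|\alpha\varsigma|^{2/3}$.

Now $\omega_I=h^{1/3}\omega_E$, and $b_\theta=h^{-1/3}p_\theta=-h^{-1/3}V'(q)/\omega$. The powers of $h$ cancel:
\[
\alpha^2\varsigma^2=\frac2\beta\Big(\frac{\omega_E}\omega\Big)^2\langle V'^2\rangle=\frac2\beta\Big(\frac{T'}T\Big)^2\langle V'^2\rangle .
\]
The limit is thus the part of the integral (\ref{Lambda}) over $\{I\in K\}$. It is the same for all limit points, which proves the convergence.

Finiteness of $\Lambda$ follows from (\ref{dom}). Positivity holds because $\langle V'^2\rangle>0$ on orbits of high energy, and $T$ is not constant on them, since it tends to zero as $E\to\infty$.
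\end{proof}

\section{Appendix}

\subsection*{Proof of Lemma \ref{symbols}}

On each cylinder choose a smooth curve $z_0(E)$ that meets every orbit once. Let $z(t,E)$ be the Hamiltonian orbit starting from $z_0(E)$, so that the point with angle $\theta$ is $z(\theta T(E)/2\pi,E)$. The bounds are trivial when $E$ stays in a compact subset of the energy interval of the cylinder. We specify $z_0$ near the two ends and interpolate smoothly in between. There are three kinds of ends.

{\it A minimum $q_c$, with critical value $E_c$.} Put $r=(E-E_c)^{1/2}$ and $(q,p)=(q_c+r\tilde q,r\tilde p)$. The orbit becomes the level $1$ of the Hamiltonian
\[
\tfrac12\tilde p^2+r^{-2}\big(V(q_c+r\tilde q)-E_c\big).
\]
This is smooth up to $r=0$, where it is a harmonic oscillator. Take $z_0$ on the half-line $\{q=q_c,\,p>0\}$. Then $q,p,\omega,\omega^{-1}$ are smooth functions of $(\theta,r)$ up to $r=0$. Since $h\pa_E=\frac12r\pa_r$, the bounds follow.

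{\it Infinite energy.} If $V$ is a polynomial of degree $2n$, put $q=E^{1/2n}\tilde q$ and $p=E^{1/2}\tilde p$, and rescale time by $E^{1/2-1/2n}$. The resulting Hamiltonian is smooth in $r=E^{-1/2n}$ up to $r=0$, and at $r=0$ its level $1$ is a regular periodic orbit. On the circle, put $p=E^{1/2}\tilde p$ and rescale time by $E^{1/2}$. The resulting Hamiltonian $\frac12\tilde p^2+rV$ has the same properties, with $r=1/E$ and two such orbits. In both cases take $z_0$ on $\{q=0\}$. The rescaled orbit and its period are smooth in $(\theta,r)$. So all the required derivatives are bounded by powers of $E$.

{\it Any other end.} As $E\to E_c\in\mathcal C$, the orbits approach either a regular periodic orbit or a finite cycle of saddles and connecting orbits. Take $z_0$ on a fixed transversal through a regular point of this limit. Put $s=\log|E-E_c|$, so that $h\pa_E=\pm\pa_s$.

Near a saddle, the Morse lemma gives coordinates in which $H-E_c=\xi\eta$. In them, after exchanging $\xi$ and $\eta$ if necessary,
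\[
X_0=\rho(\xi,\eta)\,(\xi\pa_\xi-\eta\pa_\eta)
\]
with $\rho$ smooth and positive. An orbit crosses a small box $\{|\xi|,|\eta|\le r_0\}$ along the curve
\[
(\xi,\eta)=(\pm e^u,\pm e^{s-u}),\qquad s-\log r_0\le u\le\log r_0 .
\]
On this range all derivatives of $(\xi,\eta)$ with respect to $(u,s)$ are bounded. The time elapsed since entering the box is
\[
t(u,s)=\int_{s-\log r_0}^u\frac{du'}{\rho(\pm e^{u'},\pm e^{s-u'})} .
\]
This function and all its derivatives are $O(1+|s|)$, and $\pa_ut$ is bounded below by a positive constant. Hence all derivatives of the inverse function $u(t,s)$, and of the total crossing time, are bounded by powers of $1+|s|$.

Outside the boxes the orbit consists of finitely many arcs of bounded duration, which depend smoothly on $E$ up to $E=E_c$. We now concatenate the arcs and the crossings, whose number does not depend on $E$. The period $T$ and its $s$-derivatives are bounded by powers of $1+|s|$, and so are all $(t,s)$-derivatives of $z$ for $0\le t\le T$. Moreover $T$ is bounded below by a positive constant. Substituting $t=\theta T/2\pi$ gives the required bounds.\hfill$\Box$

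\end{document}
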